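# The gradient complexity of finding stationary points in every dimension d ≥ 49

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, the number of value-and-gradient queries needed to find an ε-stationary point of a nonconvex function on ℝ^d, for every d ≥ 49. With Lipschitz gradient and Lipschitz third derivative, the answer is Θ(min{√d·ε^{-4/3}, ε^{-5/3}}). The upper bound comes from a deterministic inexact regularized Newton method. The lower bound holds for randomized algorithms and extends to every order of smoothness. It also shows that gradient descent and cubic regularization are optimal already in dimension 49.

## 1. Problem and results

Fix an integer $p\ge1$. Consider $f:\mathbb R^d\to\mathbb R$ with $f(0)-\inf f\le\Delta$, an $L_1$-Lipschitz gradient, and an $L_p$-Lipschitz $p$th derivative. For $p\ge2$ we allow $L_1=\infty$. A query at $x$ returns $f(x)$ and $\nabla f(x)$ exactly.

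Let $\mathsf Q$ be the least number of queries with which a randomized algorithm, on every such $f$, outputs $x$ with $|\nabla f(x)|\le\varepsilon$ with probability at least $1/2$. Put
$$N=\Delta L_p^{1/p}\varepsilon^{-(p+1)/p},\qquad \kappa=L_1L_p^{-1/p}\varepsilon^{-(p-1)/p}.$$
By rescaling we may assume $\varepsilon=L_p=1$, $\Delta=N$ and $L_1=\kappa$. We assume $N,\kappa\ge1$. All unspecified constants depend only on $p$.

### Previous results

**Order 1.** Gradient descent uses $O(N)$ queries. For every $p$, Carmon, Duchi, Hinder and Sidford [2] proved an $\Omega(N)$ lower bound, in dimension at least of order $N^2$. In dimension 2 the complexity is only $\Theta(1/\varepsilon)$ [3]. Fixed dimensions have been studied since Vavasis [4]; see [5] for the current bounds. I know of no $\Omega(N)$ bound in a fixed dimension for algorithms that see function values.

**Order 2.** The dimension-free bound $O(N\sqrt\kappa)$ [6] is optimal in high dimension [5, 7, 8]. Adil, Bullins, Sidford and Zhang [9] obtained $\tilde O(d+d^{1/3}N)$ and posed the problem of tight dimension-dependent bounds. Chen, Liu, Luo and Zhang [10] removed the logarithms. Wu et al. [11] announce matching gradient–Hessian lower bounds in logarithmic dimension. I have not been able to compare with their exact statements, so I claim no priority for $p=2$ in logarithmic or larger dimension.

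**Order 3.** The best upper bounds known to me are:

- $\tilde O(N\sqrt\kappa)$, that is $\tilde O(\varepsilon^{-5/3})$, by Carmon et al. [12];
- $\tilde O(dN)$ by Hinder [13], and $O(d^2+d^{4/3}N)$ by Zhou, Sugiyama and Suzuki [5];
- $\tilde O(N)$ gradients and Hessians, by He and Zhang [14];
- $\tilde O(N^{5/4}+dN^{3/4})$ when a Hessian is charged $d$ queries, by Tyurin et al. [15].

The lower bound $\Omega(\varepsilon^{-5/3})$ was proved for deterministic algorithms when $d\gtrsim\varepsilon^{-5/3}$ [7], and for randomized ones when $d\gtrsim\varepsilon^{-14/3}$ [5]; see also [16].

### New results

**Theorem 1.** For $p\in\{2,3\}$, a deterministic algorithm achieves
$$\mathsf Q\le C\min\Big\{N\sqrt\kappa,\ \ d+d^{\frac{p-1}{p+1}}N+\min\{d^{p-1},\log\kappa\}\Big\}.$$

**Theorem 2.** Let $p\ge1$, $d\ge49$ and $N\ge C$.

(a) At least $cN$ queries are needed, even if a query returns the derivatives of all orders.

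(b) $\ \mathsf Q\ge c\min\big\{N\sqrt\kappa,\ d+d^{\frac{p-1}{p+1}}N\big\}$.

For fixed $\Delta,L_1,L_p$ and small $\varepsilon$, this gives the following, uniformly in $d\ge49$ and with no logarithmic gaps.

| $p$ | $\mathsf Q$ |
|---|---|
| 1 | $\Theta(\varepsilon^{-2})$ |
| 2 | $\Theta(\min\{d^{1/3}\varepsilon^{-3/2},\ \varepsilon^{-7/4}\})$ |
| 3 | $\Theta(\min\{d^{1/2}\varepsilon^{-4/3},\ \varepsilon^{-5/3}\})$ |

The new contributions are both sides of the row $p=3$, the lower bounds in constant dimension for all $p$, and the dimension dependence in Theorem 2(b) for all $p\ge3$. Theorem 1 for $p=2$ is known [6, 10] and comes at no extra cost.

### Origin of the ideas

The algorithm builds on the framework of Curtis, Robinson and Samadi [1]. There, a regularized Newton system is solved inexactly over a subspace, and a step is accepted by comparing the actual decrease with a power of its length. No model of $f$ enters that test. We show that, with the fourth power, a few *rejected* steps certify a bound on the third derivative in the local Hessian norm. This keeps an old Hessian useful as a preconditioner.

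The argument is in the spirit of "convex until proven guilty" [12] and of Nesterov's bound on third derivatives of convex functions [17]. Lazy Hessians come from [18], and their use as preconditioners from [9]. In the lower bound, hidden paths go back to [4], and sequentially revealed linear systems appear in [7, 8].

## 2. Proof of Theorem 1

It suffices to reach gradient norm 11, since we may first replace $\varepsilon$ by $\varepsilon/11$. Let $\eta=10^{-5}$ and $H_x=\nabla^2f(x)$. Let $\mathcal T_x=\nabla^3f(x)$ if $p=3$, and $\mathcal T_x=0$ if $p=2$. Taylor's theorem gives
$$\big|f(x+h)-f(x)-\langle\nabla f(x),h\rangle-\tfrac12H_x[h,h]-\tfrac16\mathcal T_x[h,h,h]\big|\le\tfrac16|h|^{p+1},\tag{1}$$
$$\|H_{x+h}-H_x-\mathcal T_x[h]\|\le|h|^{p-1}.\tag{2}$$
Both remain true in any norm $|h|_B=\langle h,Bh\rangle^{1/2}$ with $B\succeq I$. By (1), for a unit vector $v$,
$$H_x[v,v]\le-\tfrac52r^{p-1}\quad\Longrightarrow\quad\min_\pm f(x\pm rv)\le f(x)-r^{p+1}.\tag{3}$$

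**Lemma 3.** Using two queries per product, we can compute adaptively chosen products with one symmetric matrix $\tilde H$ satisfying $\|\tilde H-H_x\|\le\eta$.

*Proof.* Orthonormalize the requested vectors into $q_1,q_2,\dots$. By (2), a central difference of gradients gives $z_i$ with $|z_i-H_xq_i|\le\eta/\sqrt{2d}$. For the analysis, complete the basis and set $z_i=H_xq_i$ for the unused vectors.

Define the symmetric matrix $\tilde H$ by $\langle q_j,\tilde Hq_i\rangle=\langle q_j,z_i\rangle$ for $j\ge i$. Its Frobenius error is at most $\eta$. The product $\tilde Hq_i$ equals $\sum_{j<i}\langle q_i,z_j\rangle q_j$ plus the component of $z_i$ orthogonal to $q_1,\dots,q_{i-1}$. It is therefore available when requested. ∎

**Lemma 4 (acceptance test).** Let $\|\cdot\|$ be a norm on a subspace $S$ such that $\|h\|\le1$ implies $|h|\le r$ and $H_x[h,h]\le r^{p+1}$. Given $a,b,c\in S$, sixteen queries either find $h$ with $|h|\le r$ and $f(x+h)\le f(x)-r^{p+1}$, or certify
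$$|\mathcal T_x[a,b,c]|\le216\,r^{p+1}\|a\|\,\|b\|\,\|c\|.$$

*Proof.* Normalize $a,b,c$. Try the eight steps $h=(\pm a\pm b\pm c)/3$ and their halves. Put $o(h)=\langle\nabla f(x),h\rangle+\frac16\mathcal T_x[h,h,h]$.

If all steps are rejected, then (1) at $\pm h$ gives $|o(h)|\le2r^{p+1}$, and likewise for $h/2$. Since $o(h)-2o(h/2)=\frac18\mathcal T_x[h,h,h]$, we get $|\mathcal T_x[h,h,h]|\le48r^{p+1}$. By polarization, $48\,\mathcal T_x[a,b,c]$ is a signed sum of the eight numbers $27\,\mathcal T_x[h,h,h]$. ∎

**Lemma 5 (Newton step).** Given $x$ and $K\ge1$, $O(\sqrt K)$ queries produce one of the following:

1. $y$ with $|y-x|\le1$ and $f(y)\le f(x)-\eta^2/16$;
2. $y$ with $|y-x|\le1$ and $|\nabla f(y)|\le1$;
3. a unit vector $v$ with $H_x[v,v]>K-\eta$.

*Proof.* Let $\lambda_k=4^{k+1}$ and $k_*=\lceil\log_4(K+4)\rceil$. Chebyshev approximation gives polynomials $\pi_k$ of degree $O(1+2^{-k}\sqrt K)$ with
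$$|1-(z+\lambda_k)\pi_k(z)|\le\eta\quad\text{on }[-3,K].$$
Starting from $y_0=x$, take $k_*$ inexact regularized Newton steps:
$$e_k=\nabla f(y_k)+\sum_{j<k}\lambda_js_j,\qquad s_k=-\pi_k(\tilde H)e_k,\qquad y_{k+1}=y_k+s_k.$$
Let $S$ be spanned by $e_{k_*}$ and all $\tilde H^ie_k$ with $k<k_*$ and $0\le i\le\deg\pi_k+1$. Compute the compression $H_S$ of $\tilde H$ to $S$. The total cost is $O(\sqrt K)$.

An eigenvalue of $H_S$ below $-3$ gives outcome 1 by (3). An eigenvalue above $K$ gives outcome 3. Otherwise, equip $S$ with the norm $\|h\|^2=\langle h,(H_S+4I)h\rangle$ and its dual $\|\cdot\|_*$. Lemma 4 applies with $r=1$. Any acceptance gives outcome 1, so assume that the $O(k_*)$ tests below all certify.

Put $\delta_k=\|e_k\|_*$ and $\rho_k=e_k+(\tilde H+\lambda_kI)s_k$. Since $\tilde H^ie_k=H_S^ie_k$ for the relevant $i$,
$$\|s_k\|\le(1+\eta)\delta_k,\qquad\|\rho_k\|_*\le\eta\delta_k.$$

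*Case $\delta_0>\eta$.* We have $\langle e_0,s_0\rangle\le-(1-\eta)\delta_0^2$. So $h=s_0/\|s_0\|$ satisfies $\langle\nabla f(x),h\rangle\le-\eta/2$. Test $(h,h,h)$ and put $\tau=\eta/4$. Then (1) gives outcome 1:
$$f(x+\tau h)-f(x)\le-2\tau^2+\tfrac12\tau^2+37\tau^3\le-\tau^2.$$

*Case $\delta_0\le\eta$.* We show by induction that $\delta_k\le\eta8^{-k}$. If this holds up to $k$, then $\|y_j-x\|\le2\eta$ for $j\le k+1$. Also
$$e_{k+1}=\rho_k+\int_0^1(H_{y_k+\tau s_k}-\tilde H)s_k\,d\tau.$$
Choose $w\in S$ with $\|w\|=1$ and $\langle e_{k+1},w\rangle=\delta_{k+1}$. Test $(y_k+s_k/2-x,\ s_k,\ w)$. With (2), this gives
$$\delta_{k+1}\le\eta\delta_k+(432\eta+2\eta+\eta)\|s_k\|\le\delta_k/8.$$
Hence $|\nabla f(y_{k_*})|\le\sqrt{K+4}\,\delta_{k_*}+\sum_k\lambda_k|s_k|\le10\eta$, which is outcome 2. ∎

With $K=\kappa+1$, outcome 3 is impossible. Iterating Lemma 5 proves the bound $O(N\sqrt\kappa)$.

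### The dimension-dependent bound

Put $R=\max\{100/\eta,\ d^{2/(p+1)}\}$ and $\lambda=R^{p-1}$. We work in rounds. In a round starting at $\bar x$, call a point *deep* if its value is at most $f(\bar x)-R^{p+1}$. Whenever a deep point is found, the next round starts there.

**Snapshot.** Compute a full symmetric matrix $\bar H$ with $\|\bar H-H_{\bar x}\|\le\eta$, using $2d$ queries. An eigenvalue below $-3\lambda$ gives a deep point by (3). Otherwise $B=\bar H/\lambda+4I\succeq I$.

Lemma 4 applies at $\bar x$ with $r=R$ and the norm $|\cdot|_B/R$. Let $H'$ be the average Hessian over a segment, possibly a single point, inside $\{y:|y-\bar x|_B\le\eta R\}$. Given $b,c$, test the triple (midpoint $-\,\bar x$, $b$, $c$). By (2), we find a deep point unless
$$|(H'-\bar H)[b,c]|\le218\eta\lambda|b|_B|c|_B\le\tfrac14\lambda|b|_B|c|_B.\tag{4}$$

**Descent.** Apply Lemma 5 in the inner product defined by $B$, with $K=2\lambda$. Repeat while outcome 1 occurs, for at most $\lfloor\eta R/2\rfloor$ calls.

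- If every call has outcome 1, then $f$ has decreased by $cR$, and the round ends.
- Outcome 3 violates (4), because $\bar H[v,v]\le\lambda|v|_B^2$. So we obtain a deep point.
- Outcome 2 gives $y_0$ with $|\nabla f(y_0)|_{B^{-1}}\le1$ and $|y_0-\bar x|_B\le\eta R/2$. We then polish.

**Polishing.** Iterate
$$e_k=\nabla f(y_k)+4\lambda(y_k-y_0),\qquad s_k=-(\lambda B)^{-1}e_k,\qquad y_{k+1}=y_k+s_k.$$
Then $e_{k+1}=(H'-\bar H)s_k$, where $H'$ is the average Hessian over the step.

While $|e_k|_{B^{-1}}$ halves at every step, the iterates stay within $B$-distance $2/\lambda$ of $y_0$. A first failure to halve violates (4), so one test gives a deep point. If halving never fails, then $|e_k|\le1$ after $O(1+\log\kappa)$ steps, since $\|B\|\le\kappa+5$. At that point $|\nabla f(y_k)|\le9$.

Alternatively, polishing can be done with $O(d^{p-1})$ queries. Use gradient differences to approximate the degree-$p$ Taylor polynomial at $y_0$, so that its gradient and Hessian are within 2 of those of $f$ on the unit ball around $y_0$. Run the iteration on this polynomial, at no query cost. Since $\lambda/4+2<\lambda/2$, a failure to halve still violates (4). Success gives $|\nabla f|\le11$.

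**Count.** There are $O(1+N/R)$ rounds. Apart from polishing, each costs $O(d+R\sqrt\lambda)=O(d)$ queries. Polishing fails at most $N/R^{p+1}\le N/d^2$ times, and the cheaper version costs $O(\min\{d^{p-1},1+\log\kappa\})$. This proves Theorem 1. ∎

## 3. A maze in constant dimension

Notation now starts afresh. We construct a function of a time $t\in\mathbb R$ and a position $z=(z',z'')\in\mathbb R^k\times\mathbb R^k$, where $k\ge24$.

The function decreases in $t$ along a hidden path and increases in $t$ away from it. A deep well must be wide in order to be smooth, so it could reveal the path. We therefore store the accumulated depth in nested, flat-bottomed *rooms* with hidden exits.

Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[1,\infty)$ and $\chi'\le2$. Put $\sigma(s)=\int_0^s\chi$ and $\langle v\rangle=\sqrt{1+|v|^2}$. Let $\beta$ be a smooth, radially nonincreasing bump with $\beta(v)=1$ for $|v|\le\frac14$ and $\beta(v)=0$ for $|v|\ge\frac12$.

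### The tree and its keys

Let $g=6/5$ and
$$T_J=2^{\lfloor g^J\rfloor-1}\quad(J\ge0),\qquad w_J=200^{J+3}\,2^{\frac34g^J}\quad(J\ge-2).$$
Since $\frac34g<1$ and $\frac32>g^2$,
$$\sum_{J\ge1}\frac{w_J}{T_{J-1}}<\infty,\qquad T_J\le w_{J-2}^2,\qquad\frac{w_{J-1}}{w_J}=\frac{2^{-g^J/8}}{200}.\tag{5}$$

Take an ordered tree whose leaves have level 0 and whose level-$J$ nodes have $T_J/T_{J-1}$ children. The root has level $h\ge1$ and may have fewer children. The number $T$ of leaves can thus be prescribed up to a factor of 2.

Each node $u$ has a *center* $c_u$ and an *exit* $o_u$ in $\mathbb R^{2k}$, with $c_{\rm root}=0$. The *keys of $u$* are its children's centers and its own exit.

If $u$ has level $J$, each of its keys is $c_u$ plus an independent offset. The two halves of the offset are independent and uniform in the ball of radius $w_J/100$. The *target* of such a key $P$ is
$$Z(P)=\{z:\ |z'-P'|\le w_{J-1}\ \text{ or }\ |z''-P''|\le w_{J-1}\}.$$
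For fixed $z$ and $c_u$, (5) gives
$$\Pr[z\in Z(P)]\le2^{1-k-3g^J}.\tag{6}$$
All keys in the subtree of $u$ lie within $w_J/50$ of $c_u$. If $u$ is not the root, their targets lie in $Z(c_u)$.

### The path

List the points as $P_0=0,P_1,\dots$ in depth-first order: first $c_u$, then the lists of its children, then $o_u$. Consecutive half-open time intervals, called *slots*, cover $[0,t_*)$. In slot $i$ the path $\gamma(t)$ moves from $P_{i-1}$ to $P_i$. This slot *belongs to* the node $u$ of which $P_i$ is a key.

We also define a width $w(t)$, initially $w_h$. If $u$ has level $J$, the slot consists of five phases, each of duration $2w_J$. All changes are interpolated using $\chi$.

1. The width $w$ changes to $w_{J-2}$.
2. The first half of $\gamma$ moves to $P_i'$.
3. The second half of $\gamma$ moves to $P_i''$.
4. The width changes to $w_{J-1}$.
5. Both $\gamma$ and $w$ stay constant.

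Outside $[0,t_*]$, both are constant. Both are 1-Lipschitz, and their $i$th derivatives are $O(w^{1-i})$ for $i\ge1$.

For a non-root node $v$ with parent $u$, let $\tau_v$ be the start of phase 5 of the slot ending at $c_v$. Put $\tau_{\rm root}=0$. The *depth* $\alpha_v(t)$ rises from 0 to $4(\tau_v-\tau_u)$ during that phase. It stays constant until phase 5 of the slot ending at $o_v$, during which it returns to 0.

Put
$$\Theta(t)=4\sigma(t+1)-4\sigma(t-t_*),\qquad b(t)=\Theta(t)-\sum_v\alpha_v(t).$$
On $[0,t_*]$ we have $\dot\Theta=4$ and $4t\le\Theta\le4t+4$. We claim that
$$0\le b\le Cw^2.\tag{7}$$

By (5), the slots in a level-$J$ subtree last $O(T_J)$ in total, and $t_*=O(T)$. Consider a slot belonging to a level-$J$ node $u$. In phases 1–4 the depths telescope to $4\tau_u$, so $0\le b=O(T_J)=O(w_{J-2}^2)$, while $w\ge w_{J-2}$.

If a child's depth rises in phase 5, the sum of depths stays at most $4t$. If $u$'s own depth falls, then $b=O(T_{J+1})=O(w_{J-1}^2)$, and $w=w_{J-1}$. Outside $[0,t_*]$ the claim is immediate. This proves (7).

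### The function

Writing $J(v)$ for the level of $v$, define
$$W(t,z)=\sigma\big(w-\langle z-\gamma\rangle\big)+b\,\beta\Big(\frac{z-\gamma}{w}\Big)\ \ge0,$$
$$M(t,z)=2\sigma(t+1)-t+\sigma(\langle z\rangle-w_h+2)-\sum_{v\ne\rm root}\alpha_v(t)\,\beta\Big(\frac{z-c_v}{w_{J(v)}}\Big)-W(t,z).$$
The summands indexed by $v$ are the rooms. The term $\sigma(\langle z\rangle-w_h+2)$ is the *wall*. The construction has two geometric properties.

**(G1)** At each time, the wall and each room present are either centered at $\gamma$, or flat on the ball $|z-\gamma|<w$. In the flat case, the room's bump equals 1 there.

Indeed, let $v$ have level $J$. From $\tau_v$ until the end of phase 1 of $v$'s first slot, $\gamma=c_v$. For the rest of the room's life, $w\le w_{J-1}$ and $|\gamma-c_v|\le w_J/50$. The same reasoning applies to the wall.

**(G2)** Room $v$ vanishes outside $Z(c_v)$. In slot $i$, $W$ vanishes outside $Z(P_{i-1})$ in phases 1–2 (for $i\ge2$), and outside $Z(P_i)$ in phases 3–5. After $t_*$, it vanishes outside $Z(o_{\rm root})$.

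Indeed, one half of $\gamma$ equals the corresponding half of that key, and $w$ is at most the radius of its target.

**Lemma 6.** The derivatives of $M$ of orders $2,\dots,p+1$ are $O(1)$, and $M(0)-\inf M=O(T)$. If $|\nabla M(t,z)|\le\frac1{10}$, then $z\in Z(o_{\rm root})$.

*Proof.* The terms built from $\sigma$ have bounded derivatives.

A level-$J$ room has depth $O(w_{J-1}^2)$ and varies on scales at least of order $w_J$ in space and time. Its derivatives of order at least 2 are therefore $O(w_{J-1}^2/w_J^2)$. At most one room per level is present, and these bounds are summable.

The $i$th derivatives of $\beta((z-\gamma)/w)$ are $O(w^{-i})$. We have $b=O(w^2)$ and $\dot b=O(w)$, and the higher derivatives of $b$ are $O(1)$. The product rule bounds the remaining term. Also $M(0)\le2$ and $M\ge-\Theta-w_h\ge-CT$.

Now suppose $|\nabla M|\le\frac1{10}$. Put $\nu=|z-\gamma|$ and $s=\chi(w-\langle\nu\rangle)$.

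If $t\le0$, then $M$ is radial in $z$, and the wall and $W$ together give radial derivative at least $\nu/\langle\nu\rangle$. Hence $\nu\le1$. There $\partial_tM=-1-2\chi(t+1)\le-1$, a contradiction.

So $t>0$. When $\nu<w$, (G1) shows that the derivative directed away from $\gamma$ is at least $s\nu/\langle\nu\rangle$. When $\nu\ge w$, we have $s=0$. In both cases $s\nu/\langle\nu\rangle\le\frac1{10}$.

If $s<1$, then $\nu>w/2$ and $s\le\frac15$. The bump multiplying $b$ vanishes near the point. So does any room whose depth is rising, because it has center $\gamma$ and scale $w$. Thus $\partial_tM\ge1-2s\ge\frac35$, a contradiction.

So $s=1$ and $\nu/\langle\nu\rangle\le\frac1{10}$. All bumps present equal 1 near the point, and $\partial_tM\le2.1-\dot\Theta$. This forces $t>t_*$, and then $|z-o_{\rm root}|\le1$. ∎

## 4. Many hard linear systems with one matrix

Fix $\delta=10^{-4}$. Let $\ell$ be a positive integer, $m=\ell/\delta$ and $r=1-1/m$. Let $U$ be a Haar-distributed unitary on $\mathbb C^n\cong\mathbb R^{2n}$, and let $e$ be an independent uniform unit vector. Put
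$$A=m^2(I-rU)^*(I-rU),\qquad\Pi=\sum_{j\in\mathbb Z}r^{|j|}U^j.$$
Then $I\preceq A\preceq4m^2I$. Since $\Pi$ is the Poisson kernel evaluated at $U$, we have $0\preceq\Pi\preceq2mI$.

With $h_j=\chi(|j|/\ell)\,r^{|j|}$, define
$$y=\frac{\Pi e}{\sqrt m},\qquad x^\star=\frac1{\sqrt m}\sum_{j\in\mathbb Z}h_jU^je,\qquad\hat x=\frac1{\sqrt m}\sum_{|j|\le5m}h_jU^je,\qquad a=Ax^\star.$$
The coefficient of $U^je$ in $\sqrt m\,a$ is
$$h_j+m^2r(2h_j-h_{j-1}-h_{j+1}).$$
It vanishes for $|j|>\ell$, and it is $O(\delta^{-2})=O(1)$ otherwise. Thus both $a$ and $x^\star-y$ are known combinations of the vectors $U^je$ with $|j|\le\ell$.

For a sufficiently large absolute constant $\Lambda$, call $(U,e)$ *good* if
$$|y|\ge\tfrac34,\qquad e^*\Pi e\le2,\qquad|x^\star-\hat x|\le\tfrac1{20},\qquad|a|\le\Lambda.$$

**Lemma 7.** The pair $(U,e)$ is good with probability $1-O(m/n)$.

*Proof.* We use the identity $\mathbb E|\operatorname{tr}U^j|^2=\min\{|j|,n\}$ for $j\ne0$ [19]. It gives
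$$\mathbb E|e^*U^je|^2=\frac{\mathbb E|\operatorname{tr}U^j|^2+n}{n(n+1)}\le\frac2n.$$
The variables $e^*U^je$ are mutually orthogonal, because $\zeta U$ has the same law as $U$ when $|\zeta|=1$. Hence $e^*(\sum_jG_jU^j)e$ has mean $G_0$ and variance at most $2\|G\|_{\ell^2}^2/n$.

By Young's inequality, $|\sum_jg_jU^je|^2$ then has mean $\|g\|_{\ell^2}^2$ and variance at most $2\|g\|_{\ell^1}^2\|g\|_{\ell^2}^2/n$.

So $|y|^2$, $e^*\Pi e$, $|x^\star-\hat x|^2$ and $|a|^2$ all have variance $O(m/n)$. Their means are, respectively, $\frac{1+r^2}{1+r}\ge0.8$, exactly 1, at most $2\exp(-10)$, and $O(1)$. Apply Chebyshev's inequality. ∎

Consider a procedure that accesses $U$ only through products with $U$ and $U^*$. Its *explored space* $D$ is the complex span of the inputs to $U$ and the outputs of $U^*$.

**Lemma 8.** Suppose the procedure makes at most $q$ products and is given $e$ at a time of its choice. The probability that $(U,e)$ is good and $\operatorname{dist}(y,D)\le0.3$ within $5\ell$ products after that time is at most $25\delta+5q/n$.

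*Proof.* Given the history, $U$ is known on $D$ and is a uniform isometry from $D^\perp$ to $(UD)^\perp$. This follows by induction from Haar invariance.

Let $V=U\mathsf P_D$, where $\mathsf P_D$ is the orthogonal projection. The conditional law is invariant under $U\mapsto V+\zeta(U-V)$ for $|\zeta|=1$. Averaging over $\zeta$ gives $\mathbb E[U^j\mid\text{history}]=V^j$ for $j\ge1$.

Suppose a product adds a unit vector $v\perp D$ to the explored space. We claim that
$$\mathbb E[v^*\Pi v\mid\text{history}]=1.\tag{8}$$
For a product with $U$, the vector $v$ is determined in advance and $Vv=0$. So only the term $j=0$ of $\Pi$ contributes. For a product with $U^*$, we have $v=U^*v'$, where $v'\perp UD$ is determined in advance. Then $v^*\Pi v=v'^*\Pi v'$ and $V^*v'=0$, and (8) follows in the same way.

Let $\mathsf P_0$ project onto the explored space at the time $e$ is given. Summing (8) gives $\mathbb E\operatorname{tr}(\mathsf P_0\Pi)\le q$. Since $e$ is independent of $(U,\mathsf P_0)$,
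$$\mathbb E|\mathsf P_0\Pi e|^2=\tfrac1n\mathbb E\operatorname{tr}(\mathsf P_0\Pi^2)\le2mq/n.$$
For each later direction $v$, Cauchy–Schwarz gives $|v^*\Pi e|^2\le(v^*\Pi v)(e^*\Pi e)$. On the good event, therefore,
$$m|\mathsf P_Dy|^2\le|\mathsf P_0\Pi e|^2+2\sum_vv^*\Pi v.$$
By (8), the right side has mean at most $2mq/n+10\ell$. The event in the lemma implies $|\mathsf P_Dy|^2\ge0.4$. Apply Markov's inequality. ∎

## 5. Putting the linear systems into the maze

Let $p\ge2$. We select some leaves to be *gated* and group them into *epochs* of $R$ gated leaves. Each epoch $E$ has a time window and a cutoff $\theta_E(t)$. We use one of two designs.

**Design I.** All leaves are gated and form one epoch. Thus $R=T$, the window is $\mathbb R$, and $\theta_E\equiv1$.

**Design II.** Here we require $R\le T/3$ and $m^2\le R^{p-1}$. Form $\lfloor T/(3R)\rfloor$ groups of $3R$ consecutive leaves, and gate the middle $R$ leaves of each. A group's window $[t_0,t_1)$ runs from the start of its first leaf's slot to the end of its last. Put
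$$\theta_E(t)=\chi\Big(\frac{t-t_0}R\Big)^p\chi\Big(\frac{t_1-t}R\Big)^p.$$

In both designs the windows are disjoint, at least $T/6$ leaves are gated, and $\theta_E=1$ on the slots of the gated leaves of $E$.

Assume $n\ge C_1Rm$ for a large constant $C_1$. Independently for each epoch, draw one matrix $U_E$ and a vector $e_u$ for each gated leaf $u$. Condition on all pairs $(U_E,e_u)$ being good. By Lemma 7 this event has probability at least $1/2$. We obtain $A_E$, $a_u$, $x_u^\star$ and $\hat x_u$.

Fix the following smooth cutoffs.

- The function $\psi$ satisfies $\psi(s)=s$ for $|s|\le\Lambda(\Lambda+2)$. Its derivative has compact support and takes values in $[0,1]$.
- The function $\omega$ equals 1 on $[0,1]$. The product $s^2\omega(s)$ is nondecreasing, and constant for $s\ge2$.
- The functions $\xi_u,\vartheta_u:\mathbb R\to[0,1]$ are supported inside the slot of the leaf $u$. We require $\xi_u=1$ in phase 2. On the support of $\xi_u$ we require $\vartheta_u=1$ and $w\le w_0/8$. All leaves use translates of the same pair.

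With $\rho=(\Lambda+2)m^{2/(p-1)}$ and $x\in\mathbb C^n$, put
$$\Phi_E(x)=\tfrac12x^*(A_E-I)x\ \omega(|x|/\rho),$$
$$G=\tfrac12|x|^2+\sum_E\theta_E(t)\Phi_E(x)-\sum_{u\text{ gated}}\vartheta_u(t)\,\beta\Big(\frac{z-c_u}{w_0}\Big)\,\psi(\operatorname{Re}a_u^*x),$$
$$\Gamma=\sum_{u\text{ gated}}\xi_u(t)\,W(t,z)\,\big(1-\beta(2(x-\hat x_u))\big).$$
The hard function is $F=M+\Gamma+\mu G$, for a small constant $\mu>0$. In phase 2 of a gated slot, $\Gamma$ cancels $W$ unless $x$ is close to $\hat x_u$.

**Lemma 9.** We have $\|\nabla^2F\|=O(m^2)$, $\|\nabla^{p+1}F\|=O(1)$ and $F(0)-\inf F=O(T)$. If $|\nabla F(t,z,x)|\le\mu/20$, then $z\in Z(o_{\rm root})$.

*Proof.* In Design II, $\rho=O(R)$. So in both designs the $i$th derivative of $\theta_E\Phi_E$ is $O(m^2\rho^{2-i})$. The terms indexed by leaves are bounded, have bounded derivatives, and have disjoint time supports. Since $\Phi_E\ge0$, the first three claims follow from Lemma 6.

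Suppose $|\nabla F|\le\mu/20$.

*The vector $x$ is bounded.* We have $|\hat x_u|\le\Lambda+\frac1{20}$, and $\Phi_E$ is radially nondecreasing. If $|x|>\Lambda+1$, then $\nabla_x\Gamma=0$ and the radial derivative of $G$ is at least $|x|-\Lambda>1$. This is impossible. So $|x|\le\Lambda+1$, where the cutoffs $\psi$ and $\omega$ have no effect.

*The gate has zero gradient.* If every $\xi_uW$ vanishes at the point, then $\Gamma\ge0$ attains its minimum there, so $\nabla\Gamma=0$. Otherwise $\xi_uW>0$ for some $u$. Then $|z-c_u|<w_0/4$ and
$$\nabla_xF=\mu A_E(x-x_u^\star)+\lambda(x-\hat x_u),$$
where $\lambda\ge0$, and $\lambda>0$ only if $|x-\hat x_u|\ge\frac18$.

Since $|\hat x_u-x_u^\star|\le\frac1{20}$, the last term has nonnegative inner product with $x-x_u^\star$. Hence $|x-x_u^\star|\le\frac1{20}$ and $|x-\hat x_u|<\frac18$. Again $\nabla\Gamma=0$.

*The remaining perturbation is small.* We now know $|\nabla_xG|\le\frac1{20}$. The leaf terms contribute $O(1)$ to $\nabla_{t,z}G$.

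If $\dot\theta_E\ne0$, no leaf term is present, so $|x+\theta_E(A_E-I)x|\le1$. This gives $|x|\le1$, $\theta_E\Phi_E\le1$ and $\Phi_E\le2m^2\le2R^{p-1}$. Therefore
$$|\dot\theta_E|\Phi_E\le\frac{2p}R(\theta_E\Phi_E)^{(p-1)/p}\Phi_E^{1/p}\le4p.$$
Thus $|\nabla M|=O(\mu)$. For small $\mu$, Lemma 6 applies. ∎

## 6. Proof of Theorem 2

We treat $M$ and $F$ together. For $M$, set $m=1$ and gate no leaves. Assume $m\le k$. By averaging, it suffices to consider a deterministic algorithm on the random instance. Count its output as a last query, and let $K$ be the total number of queries.

### A disclosure game

At any moment a prefix $P_0,\dots,P_j$ is *known*; initially $j=0$. For a gated leaf, $a_u$ is disclosed with $c_u$, and $\hat x_u$ with $o_u$. A node is *open* if its center is known and its exit is not. An unknown key of an open node is *live*.

Process a query $(t,z,x)$ in two steps, updating $j$ as keys are disclosed.

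1. If $z$ lies in the target of a live key, take the highest node $u$ having such a key. Disclose everything up to $o_u$. We say that $u$ *collapses*.
2. If $t$ lies in slot $j+1$, disclose $P_{j+1}$, unless the slot belongs to a gated leaf $u$ and $|x-\hat x_u|>\frac14$.

We claim that the answer to the query is now determined by the disclosed data and the term $\theta_E\Phi_E$.

After step 1, $z$ avoids the targets of all live keys. Since targets are nested, it avoids the targets of all unknown keys. After step 2 there are three cases.

- If $t$ precedes slot $j+1$, or all keys are known, every relevant term is known.
- If $t$ follows slot $j+1$, every term involving unknown data vanishes near the query, by (G2).
- Otherwise $t$ lies in a gated slot and $|x-\hat x_u|>\frac14$. Then $\Gamma-W=-(1-\xi_u)W$. This is known in phase 1, is zero in phase 2, and vanishes outside $Z(o_u)$ in phases 3–5.

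This proves the claim. For $M$, it covers derivatives of all orders. By Lemmas 6 and 9, an algorithm that succeeds ends with all keys known.

### Few leaves are skipped

Put $K_J=2^JmT_J$. Only one node per level is open at a time. So at most $K/K_J$ level-$J$ nodes are open for more than $K_J$ queries. Over all levels, such nodes contain at most $2K/m$ leaves.

Call a level-$J$ node *lucky* if one of the first $K_J$ queries after it opens hits the target of one of its live keys.

Fix one of its keys $P$, and condition on all randomness except the offset of $P$. Until $P$ is hit or disclosed, the run agrees with the run in which the test for $P$ is omitted. That run does not depend on the offset. So (6) applies to each of these $K_J$ queries.

The node has at most $2T_J$ keys. It is therefore lucky with probability at most
$$2T_JK_J\,2^{1-k-3g^J}\le m2^{-k}\,2^{J-g^J}.$$
Let $X$ count the leaves in subtrees of lucky nodes. Since $\sum_J2^{J-g^J}<128$, $m\le k$ and $k\ge24$,
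$$\mathbb EX\le T/1000.\tag{9}$$
In total, step 1 discloses at most $2K/m+X$ leaf exits.

For $M$, step 2 discloses at most $K$ keys. Success thus requires $T\le3K+X$. If $K\le T/6$, this has probability at most $1/500$.

### Few gates are passed quickly

Now consider $F$. An epoch is *heavy* if more than $Rm$ queries have $t$ in its window. Heavy epochs contain at most $K/m$ gated leaves. Also, at most $K/\ell$ leaves are open for more than $\ell$ queries.

Call a gated leaf *fast* if its epoch is not heavy and step 2 discloses its exit within $\ell$ queries after it opens. We show that each gated leaf is fast with probability at most $1/100$.

Fix all randomness except the data of one epoch. For now, draw those data without conditioning on goodness; the game is still well defined. We simulate the game until the epoch becomes heavy, accessing $U=U_E$ only through products.

A query in the window is answered using $Ux$ and $U^*x$. When the center of a gated leaf $u$ of this epoch is disclosed, the simulator does the following.

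1. It receives $e_u$. With $2\ell+1$ products it computes $a_u$ and puts $U^je_u$, $|j|\le\ell$, into the explored space.
2. It continues tentatively, pretending that every test of $|x-\hat x_u|\le\frac14$ fails. It stops after $\ell$ queries, or earlier if the run ends or a collapse closes the leaf. This takes at most $2\ell$ products.
3. It computes $\hat x_u$ with $10m$ products. If some tentative query actually passed the test, it rewinds the game to the first such query.

This reproduces the game exactly, with at most $q=13Rm$ products. In particular, the gate tests give the simulator no information beyond its products.

If $u$ is fast, a tentative query has $|x-\hat x_u|\le\frac14$. Both $x$ and $x_u^\star-y_u$ lie in the explored space $D$ within $5\ell$ products after $e_u$ is received. If $(U,e_u)$ is good, then
$$\operatorname{dist}(y_u,D)\le|x-x_u^\star|\le0.3.$$
Apply Lemma 8. Conditioning on the epoch being good at most doubles the probability. So $u$ is fast with probability at most $2(25\delta+65/C_1)\le1/100$.

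Let $Y$ count the fast leaves. Success requires
$$T/6\le3K/m+K/\ell+X+Y.$$
If $K\le\ell T/100$, this forces $X+Y\ge T/8$. By (9) and $\mathbb EY\le T/100$, that has probability below $1/10$. Hence $F$ requires $\Omega(mT)$ queries.

### Choice of parameters

Replace $F$ by $f(v)=(20C_2/\mu)F(v/C_2)$ for a large constant $C_2$, and treat $M$ in the same way. The gradient threshold becomes 1, while $L_p\le1$, $L_1\le m^2$, and the initial gap is $O(T)$. Choose $T\asymp N$ so that this gap is at most $N$. Extend $f$ constantly along any unused coordinates.

The function $M$ with $k=24$ has 49 variables. This proves (a). It also proves (b) when $p=1$, or when $d$ or $\kappa$ is bounded by a constant.

Otherwise, put $k=n=\lfloor(d-1)/4\rfloor$ and $n'=n/C_1$. Design I permits $m\le m_1:=n'/T$.

With $R=\lfloor n'^{\,2/(p+1)}\rfloor$, Design II permits $m\le m_2:=R^{(p-1)/2}$, provided $R\le T/3$. If $R>T/3$, then $m_2\le n'/R<3m_1$.

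So one of the designs permits every positive multiple $m$ of $1/\delta$ up to
$$\min\Big\{\sqrt\kappa,\ \tfrac13\max\{m_1,m_2\}\Big\}\ \asymp\ \min\Big\{\sqrt\kappa,\ \frac dN+d^{\frac{p-1}{p+1}}\Big\},$$
and every such $m$ is at most $k$. If this limit is below $1/\delta$, then (b) follows from (a). Otherwise, take the largest permitted $m$ in the bound $\Omega(mT)$. ∎

## 7. What remains open

The lower bounds do not cover $3\le d\le48$; I did not optimize the number 49. For $p\ge4$ I have no matching upper bound. For $p=3$, the bounds can differ by more than a constant only when both $\log\kappa>d+\sqrt d\,N$ and $N<d^{3/2}$. All results concern exact queries on $\mathbb R^d$, and the constants are large.
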